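\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb}
\usepackage[a4paper,centering]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\im}{\mathrm{i}}
\newcommand{\ul}{\mathrm{uloc}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
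\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\met}{\mathfrak{g}}
\newcommand{\sens}{\mathsf{e}}

\begin{document}
\title[A counterexample to Leray's problem]{A counterexample to Leray's problem for periodic and almost periodic flows in a plane channel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that Leray's problem with a time-periodic flux can have no solution. For every viscosity we construct a plane channel with two straight outlets, arbitrarily close to a strip, and a smooth periodic flux with the following property. No uniformly locally bounded solution of the unforced Navier--Stokes equations with no-slip walls tends to the Poiseuille-type flows in both outlets uniformly in time, and none stays at bounded $H^1$ distance from them. No smallness, periodicity or almost periodicity of the solutions is assumed.

Exactly one solution has the required behaviour in the first outlet, and in the second outlet it converges to a wave train.
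\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Leray's problem asks for a viscous incompressible flow that carries a given flux through a domain with straight outlets and becomes fully developed far out in each of them. For a small constant flux it was solved by Amick \cite{Ami}. Lady\v{z}henskaya and Solonnikov \cite{LS} found steady solutions with uniformly bounded local energy for every flux, but identified their behaviour at infinity only for small flux. Beir\~ao da Veiga \cite{Bei} posed the problem for time-periodic fluxes, with blood flow in mind, and Berselli and Romito \cite{BR} for almost periodic ones. In both papers the fully developed flow is constructed for all data, while the nonlinear problem is solved only if the viscosity is large compared with the flux.

The central question is whether such a restriction is needed. Recent work on the steady problem gives positive partial results. Poiseuille flow is locally unique and structurally stable for every flux, both in a strip \cite{GGKRS} and among axisymmetric flows in a round pipe \cite{WX}. It is also the only bounded axisymmetric steady flow without backflow \cite{SWX}. We prove that for periodic fluxes in the plane, and hence for almost periodic ones, \emph{the restriction cannot be removed}. We know of no earlier result of this kind in the literature.

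\subsection{Setting of the problem}
A \emph{channel} is a domain $O=\{(x,y):y_-(x)<y<y_+(x)\}$, where $y_-<y_+$ are smooth, $y_\pm=\pm d$ for $x\le-2$, and $y_\pm=\pm1$ for $x\ge2$. Its outlets are $O_1=O\cap\{x<-2\}$ and $O_2=O\cap\{x>2\}$, with half-widths $d_1=d$ and $d_2=1$. We study
\begin{equation}\label{eq:nse}
\begin{cases}
\partial_tu-\nu\Delta u+(u\cdot\nabla)u+\nabla\pi=0,\quad \Div u=0&\text{in }\R\times O,\\
u=0&\text{on }\R\times\partial O,\\
\int_{y_-(x)}^{y_+(x)}u\cdot(1,0)\,dy=f(t).
\end{cases}
\end{equation}
In $O_i$ the \emph{basic flow} $w_i$ is the unique bounded solution with flux $f$ that is parallel to the walls and independent of $x$. Leray's problem is to solve \eqref{eq:nse} with $u-w_i\to0$ at infinity in $O_i$, uniformly in time. In \cite{BR} the condition at infinity is imposed in the form
\begin{equation}\label{eq:leray}
\sup_{t\in\R}\|u(t)-w_i(t)\|_{H^1(O_i)}<\infty,\qquad i=1,2,
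\end{equation}
or with a mean square in time in place of the supremum. We rule out all three versions.

\begin{remark}
Instability of the basic flow does not by itself prevent solvability. Leray's problem could have an unstable solution, or a large one that no perturbation argument detects. We therefore design a flux for which \emph{all} solutions can be controlled.

Each period contains a long rest, after which every solution is small. A much longer phase follows, in which small disturbances are weakly damped and carried to the right. This forces uniqueness among the solutions that are laminar on the left. A phase of unstable Poiseuille flow then compensates for the damping, so that the right outlet supports a small wave train. A small deformation of the wall excites exactly this wave train.
\end{remark}

The only fact from hydrodynamic stability theory that we use is that plane Poiseuille flow has an unstable eigenvalue at some Reynolds number \cite{GGN,WPN,BLMTW}. Several ideas are borrowed. Energy estimates in a strip with a weight adapted to the size of the solution are due to Zelik \cite{Zel,AZ}. The description of heat flows by one Gevrey function comes from control theory \cite{LMR}. Convective instability \cite{HM} and the generation of waves by a wall deformation \cite{Gol} are classical in fluid mechanics. The use of group velocities and exponential weights to match wave trains follows the spirit of \cite{SS}.

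\medskip
\noindent\textbf{Plan of the paper:} Section~\ref{sec:setting} states the main theorem and proves estimates valid for solutions of any size. Section~\ref{sec:basic} is linear and constructs the flux. Section~\ref{sec:nonlinear} constructs the channel and the solution, and proves uniqueness.

\section{Leray's problem in the framework of uniformly local solutions}\label{sec:setting}

\subsection{Functional setting}
\begin{definition}
A \emph{solution} is a field $u$ satisfying \eqref{eq:nse} for some pressure, and such that $u$, $\nabla u$, $\nabla^2u$, $\partial_tu$ have bounded $L^2$ norms on the intersections of $\R\times O$ with unit cubes.
\end{definition}

Set $O^j=O\cap\{|x-j|<1\}$.

\begin{theorem}\label{thm:main}
Let $\nu>0$, $\delta>0$ and $l\in\mathbf N$. There are a channel $O$ with $\|y_\pm\mp1\|_{C^l}<\delta$, a period $T>0$, a $T$-periodic flux $f\in C^\infty(\R)$ and a $T$-periodic solution $u_*$ with the following properties.
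\begin{enumerate}
\item[(i)] There is a field $v$, periodic in $t$ and in $x$, with $v(t)\not\equiv0$ for every $t$, such that
\[
\sup_t\|u_*-w_1\|_{H^1(O^{-j})}+\sup_t\|u_*-w_2-v\|_{H^1(O^{j})}\le Ce^{-cj}\qquad(j\ge3)
\]
for some $C,c>0$.
\item[(ii)] Let $u$ be a solution such that, for one time $t_0$,
\begin{equation}\label{eq:left}
\lim_{j\to-\infty}\|u(t_0)-w_1(t_0)\|_{H^1(O^j)}=0.
\end{equation}
Then $\|u(t)-u_*(t)\|_{L^2(O^j)}\to0$ as $t\to+\infty$, for every $j$.
\item[(iii)] If \eqref{eq:left} holds uniformly in $t_0\in\R$, then $u=u_*$.
\end{enumerate}
\end{theorem}

\begin{corollary}
For this channel and this flux, Leray's problem has no solution. No solution converges to $w_1$ and $w_2$ in the local $H^1$ norm uniformly in time. No solution satisfies \eqref{eq:leray}, even with the supremum replaced by a Stepanov or Besicovitch norm.
\end{corollary}

\begin{proof}
Each of these conditions implies \eqref{eq:left} at some time. By (i) and (ii) there is $c>0$ such that, on every sufficiently distant segment of $O_2$ one wavelength long, $\liminf_{t\to+\infty}\|u(t)-w_2(t)\|_{L^2}\ge c$. This excludes uniform convergence and gives $\|u(t)-w_2(t)\|_{L^2(O_2)}\to\infty$.
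\end{proof}

By the scaling $u\mapsto\nu u(\nu t,\cdot)$ we may take $\nu=1$. We write $u=\nabla^\perp\Psi=(\Psi_y,-\Psi_x)$ and pull $\Psi$ back to the strip $\Sigma=\R\times(-1,1)$. The Euclidean metric becomes a metric $\met$ on $\Sigma$, and \eqref{eq:nse} is equivalent to
\begin{equation}\label{eq:psi}
\cP(\Psi):=\partial_t\Delta\Psi-\Delta^2\Psi+\cN(\Psi,\Psi)=0,\qquad \Psi=\pm\tfrac f2,\quad \Psi_y=0\quad\text{at }y=\pm1.
\end{equation}
Here $\cN(\Psi_1,\Psi_2)=\Div(\Delta\Psi_2\nabla^\perp\Psi_1)$, and all operators refer to $\met$. We always assume $\|\met-I\|_{W^{5,\infty}}\le\eta_0$, where $\eta_0$ is a small absolute constant. For a time interval $I$ put
\[
X=H^2_0(\Sigma),\quad \EE(I)=L^2(I;H^3\cap X)\cap H^1(I;H^1_0)\cap C(\bar I;X),\quad \FF(I)=L^2(I;H^{-1}).
\]
We also use these spaces with weights $e^{\varpi(x)}$, where $\|\varpi'\|_{W^{4,\infty}}\le\gamma_0$ and $\gamma_0$ is a small absolute constant. The subscript $\gamma$ denotes the weight $e^{-\gamma x}$. The subscript $\ul$ denotes the supremum over $x_0$ of the norms with weights $\sech(\gamma'(x-x_0))$. Different small $\gamma'>0$ give equivalent norms.

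\subsection{Linear estimates}
Let
\[
\cL[\Psi_1,\Psi_2]z=\partial_t\Delta z-\Delta^2z+\cN(\Psi_1,z)+\cN(z,\Psi_2),
\]
so that $\cP(\Psi_1)-\cP(\Psi_2)=\cL[\Psi_1,\Psi_2](\Psi_1-\Psi_2)$.

\begin{lemma}\label{lem:linear}
Let $\Psi_1,\Psi_2$ be bounded by $M$ in $L^\infty(I;H^2_\ul)$, where $I=(t_0,t_1)$. The Cauchy problem for $\cL=\cL[\Psi_1,\Psi_2]$ is uniquely solvable in each of the weighted or uniformly local spaces, and in each of them
\[
\|z\|_{\EE(I)}\le C_Me^{C_M|I|}\big(\|z(t_0)\|_X+\|\cL z\|_{\FF(I)}\big).
\]
For fixed $I$, the solution operator conjugated by $e^\varpi$ is Lipschitz continuous in operator norm with respect to $\met$, $\varpi'$, $\Psi_1$ and $\Psi_2$.
\end{lemma}

\begin{proof}
For $\met=I$, $\varpi=0$ and $\Psi_i=0$ the equation is generated by a positive self-adjoint operator on $H^1_0$, with form domain $X$ and domain $H^3\cap X$. Hence $z\mapsto(\cL z,z(t_0))$ is an isomorphism from $\EE$ to $\FF\times X$, uniformly in $I$. The metric and the weight change $\cL$ by an operator of norm $O(\eta_0+\gamma_0)$. Sobolev inequalities on unit cells give, with any of the weights,
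\[
\|\cN(\Psi_1,z)+\cN(z,\Psi_2)\|_{H^{-1}}\le CM\|z\|_{H^2}^{1/2}\|z\|_{H^3}^{1/2}.
\]
These terms therefore have norm $O(M|I|^{1/4})$ from $\EE$ to $\FF$. A Neumann series on short intervals, followed by iteration, proves the lemma.
\end{proof}

The same inequality shows that $\cN:\EE_\ul\times\EE_\ul\to\FF_\ul$ is bounded. Since $\sech\gamma x\le2e^{-\gamma x}$, uniqueness implies that a solution in $\EE_\ul$ with data in $X_\gamma$ and $\FF_\gamma$ belongs to $\EE_\gamma$.

\subsection{A bound for all solutions}
We use maximal regularity for the Stokes operator in a layer. It follows from the invertibility of that operator \cite{AW}, the boundedness of its imaginary powers \cite{Abe}, and the Dore--Venni theorem. In terms of stream functions it reads as follows. For $\met=I$, $1<q<\infty$ and the time interval $(-\infty,t_0)$,
\begin{equation}\label{eq:maxreg}
\|z_t\|_{L^q(W^{1,q})}+\|z\|_{L^q(W^{3,q})}\le C_q\|\partial_t\Delta z-\Delta^2z\|_{L^q(W^{-1,q})},
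\end{equation}
whenever $z=z_y=0$ on $\partial\Sigma$ and the left side is finite. We need only $q=4/3$. By absorption, \eqref{eq:maxreg} also holds for our metrics, and with smooth exponential weights in $(t,x)$ of rate at most $\gamma_0$.

\begin{proposition}\label{prop:bound}
Let $\Psi$ be a solution for $t<t_1$, with $\|f\|_{W^{1,\infty}}\le K$. On every unit time interval, the uniformly local norms of $\Psi$ in $L^\infty(H^2)\cap L^2(H^3)\cap H^1(H^1)$ are bounded by a constant depending only on $K$. If $f=0$, then $\Psi=0$.
\end{proposition}

\begin{proof}
Constants in this proof depend only on $K$. Choose a Hopf cut-off $\varrho(y)$, equal to $\pm\frac12$ near $\pm1$, with $|\varrho'|\le\epsilon_0/(1-|y|)$ and $\epsilon_0K$ small. Put $\Xi=f(t)\varrho(y)$ and $\psi=\Psi-\Xi$.

\emph{The local energy.} Let $\mathsf m=\sup_t\|\psi\|_{H^1_\ul}$, which is finite. Fix $t_0<t_1$ and divide $\{t<t_0\}\times\Sigma$ into cells $Q_j$ of unit length in $t$ and $x$. They are indexed by $j=(j_1,j_2)\in\Z^2$, with $j_1\le0$ measured from $t_0$. Let $D_j$ be the $L^2_tH^2$ norm of $\psi$ on $Q_j$. By Lady\v{z}henskaya's inequality,
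\begin{equation}\label{eq:L4}
\|\psi\|_{L^4(Q_j)}+\|\nabla\psi\|_{L^4(Q_j)}\le C\mathsf m^{1/2}D_j^{1/2}.
\end{equation}
Thus \eqref{eq:maxreg}, with a weight centred on $Q_j$, gives
\begin{equation}\label{eq:psit}
\|\nabla\psi_t\|_{L^{4/3}(Q_j)}\le C\sum_ie^{-\gamma_0|i-j|}\big(1+D_i+\mathsf m^{1/2}D_i^{3/2}\big).
\end{equation}

Test \eqref{eq:psi} with $-\theta\psi$, where $\theta=\sech(\epsilon(x-x_0))$ and $\epsilon$ is small. The nonlinear term becomes
\[
\int\Delta\Psi\,\big(\theta\,\nabla^\perp\Xi\cdot\nabla\psi+\psi\,\nabla^\perp\Psi\cdot\nabla\theta\big).
\]
By Hardy's inequality, $\int\theta|\Delta\psi||\nabla\Xi||\nabla\psi|$ is absorbed by the dissipation. So are the quadratic terms that contain a derivative of $\theta$ and no time derivative. We obtain
\[
\frac d{dt}\int\theta|\nabla\psi|^2+c\int\theta\sum_{i\le2}|\nabla^i\psi|^2\le\frac C\epsilon+C\epsilon\int\theta|\psi|\big(|\Delta\psi||\nabla\psi|+|\nabla\psi_t|\big).
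\]
Multiply by $e^{c_1(t-t_0)}$, with $c_1>0$ small, and integrate over $t<t_0$. Put $\vartheta_j=e^{c_1j_1}\theta(j_2)$. For $c_1,\epsilon\le\gamma_0/4$, the estimates \eqref{eq:L4}, \eqref{eq:psit} and Young's inequality give
\[
\int\theta|\nabla\psi(t_0)|^2+c\sum_j\vartheta_jD_j^2\le\frac C\epsilon+C\epsilon(1+\mathsf m)\sum_j\vartheta_j(1+D_j^2).
\]
Take $\epsilon=c_2/(1+\mathsf m)$ with $c_2$ small, and use $\sum\vartheta_j\le C/\epsilon$. The supremum over $t_0$ and $x_0$ gives $\mathsf m^2+\sup_jD_j^2\le C(1+\mathsf m)$. Hence $\mathsf m$ and all $D_j$ are bounded by $C$. If $f=0$, the terms coming from $\Xi$ are absent, the whole right side is absorbed, and $\mathsf m=0$.

\emph{The strong norm.} Let $\mathsf n<\infty$ be the supremum of $\|\psi\|_{\EE_\ul(I)}$ over unit intervals $I$. Let $\Sigma_j=\Sigma\cap\{|x-j|<2\}$. Test \eqref{eq:psi} with the solution $\varphi\in H^1_0$ of $\Delta\varphi=\mathbf 1_{\Sigma_j}\psi_t$. Its $H^2(\Sigma_i)$ norm is at most $Ce^{-c|i-j|}\|\psi_t\|_{L^2(\Sigma_j)}$. We have $\langle\Delta^2\psi,\varphi\rangle=\int\Delta\psi\Delta\varphi-\int_{\partial\Sigma}\Delta\psi\,\partial_n\varphi$, and $\Delta\psi\nabla^\perp\psi$ is the divergence of a quadratic expression in $\nabla\psi$. The trace inequality yields
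\[
\|\psi_t\|_{L^2(\Sigma_j)}\le C\sum_ie^{-c|i-j|}\Big(1+\|\psi\|_{H^2(\Sigma_i)}^{1/2}\|\psi\|_{H^3(\Sigma_i)}^{1/2}+\|\nabla\psi\|^2_{L^4(\Sigma_i)}\Big).
\]
Consequently $\int_I\|\psi_t\|^2_{L^2(\Sigma_j)}\le C(1+\mathsf n)$.

Let $z$ be $\psi$ times a cut-off in $x$ supported in $\Sigma_j$ and equal to $1$ for $|x-j|\le1$. Then $G=\partial_t\Delta z-\Delta^2z$ satisfies
\[
\|G\|_{H^{-1}}\le C\big(\|\nabla\psi\|_{L^4}\|\Delta z\|_{L^4}+1+\|\psi\|_{H^2}+\|\psi\|^2_{W^{1,4}}+\|\psi_t\|_{L^2}\big),
\]
where the norms of $\psi$ are taken on $\Sigma_j$. Test with $-z_t$ and use $\|z\|_{H^3}\le C(\|\nabla z_t\|_{L^2}+\|G\|_{H^{-1}})$. This gives
\begin{multline*}
\frac d{dt}\|\Delta z\|^2_{L^2}+c\big(\|z\|^2_{H^3}+\|\nabla z_t\|^2_{L^2}\big)\\
\le C\|\nabla\psi\|_{L^4}^4\|\Delta z\|_{L^2}^2+C\big(1+\|\psi\|^2_{H^2}+\|\psi\|^4_{W^{1,4}}+\|\psi_t\|^2_{L^2}\big).
\end{multline*}
By \eqref{eq:L4} and the uniform Gronwall lemma, $\mathsf n^2\le C(1+\mathsf n)$.
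\end{proof}

By the Aubin--Lions lemma, families of solutions obeying this bound are relatively compact in $L^2_tH^2\cap C_tH^1$, locally in $(t,x)$. This suffices to pass to the limit in \eqref{eq:psi}.

\begin{corollary}\label{cor:rest}
For $K,\eta>0$ there is $T_0$ with the following property. If $\|f\|_{W^{1,\infty}}\le K$ and $f=0$ on $[t-T_0,t]$, then every solution satisfies $\|\Psi(t)\|_{X_\ul}\le\eta$.
\end{corollary}

\begin{proof}
Otherwise, after translations, there are metrics $\met_n$ and solutions $\Psi_n$ with zero flux on $[-n,0]$ and $\|\sech(\gamma'x)\Psi_n(0)\|_X>\eta$. Along a subsequence they converge locally to a metric and a solution with zero flux for $t<0$. That solution vanishes by Proposition~\ref{prop:bound}. Hence $\|\sech(\gamma'x)\Psi_n(t_n)\|_X\to0$ for some $t_n\in(-1,0)$. Lemma~\ref{lem:linear}, applied to $\cL[\Psi_n,0]\Psi_n=0$, gives a contradiction.
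\end{proof}

\section{Construction of the basic flow}\label{sec:basic}

\subsection{Words}
Consider the following entire functions of $\xi$:
\[
\cW(\xi,y)=\frac32\,\frac{\cosh\sqrt\xi-\cosh(\sqrt\xi\,y)}{\xi}=\frac32\sum_{n\ge0}\frac{1-y^{2n+2}}{(2n+2)!}\,\xi^n,\qquad \Phi(\xi)=\int_{-1}^1\cW\,dy.
\]
We have $\Phi(0)=1$ and $\cW(0,y)=U_P(y):=\frac34(1-y^2)$. For a Gevrey function $g(t)$ of order $3/2$, the series
\begin{equation}\label{eq:flat}
f=\Phi(\partial_t)\Phi(d^2\partial_t)g,\quad U_1=\cW(d^2\partial_t,y)\Phi(\partial_t)g,\quad U_2=\cW(\partial_t,y)\Phi(d^2\partial_t)g
\end{equation}
converge with all their derivatives, and are entire in $y$ and $d$. Since $\xi\cW-\cW_{yy}$ does not depend on $y$, the fields $w_i=(d_i^{-1}U_i(t,y/d_i),0)$ are the basic flows with flux $f$. The formulas are local in time, so both flows vanish wherever $g$ vanishes identically.

Put $\Delta_k=\partial_y^2-k^2$. A perturbation $e^{\im kx}\phi(t,y)$ of the stream function in the rescaled outlet $i$ obeys the linearized equation
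\begin{equation}\label{eq:OS}
d_i^2\,\partial_t\Delta_k\phi=\Delta_k^2\phi-\im k\big(U_i\Delta_k\phi-\partial_y^2U_i\,\phi\big),\qquad\phi=\phi_y=0\ \text{ at }y=\pm1.
\end{equation}
Give $H^1_0(-1,1)$ the scalar product $(\phi,\chi)=\int\phi_y\bar\chi_y+k^2\phi\bar\chi$, with norm $\|\cdot\|$. Then \eqref{eq:OS} reads $d_i^2\phi_t=-A\phi-\im kB_{U_i}\phi$, where
\[
(A\phi,\chi)=\int\Delta_k\phi\,\Delta_k\bar\chi,\qquad(B_U\phi,\chi)=\int(U_{yy}\phi-U\Delta_k\phi)\bar\chi.
\]
The operator $A$ is self-adjoint with compact resolvent, and $A>k^2$. Moreover $\|B_U\|\le C\|U\|_{C^2}$, uniformly in $k\in\R$. We use the instability of plane Poiseuille flow in the following form.

\begin{theorem}[{\cite[Theorem 1.1]{GGN}}; computer-assisted proofs in \cite{WPN,BLMTW}]\label{thm:GGN}
There are $\mathcal R>0$ and $k>0$ such that $-A-\im k\mathcal RB_{U_P}$ has an eigenvalue with positive real part.
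\end{theorem}

We assemble $g$ from three kinds of pieces.
\begin{itemize}
\item The \emph{rest} $R_\tau$ is $g=0$ for a time $\tau$.
\item The \emph{loop} $L_\alpha$, for $|\alpha|\le1$, is $g=\alpha g_0$ on $[0,1]$. Here $g_0\ge0$ is a fixed nonzero Gevrey function supported in $(0,1)$.
\item The \emph{plateau} $\Pi_\tau$ rises from $0$ to $\mathcal R$ along a fixed Gevrey ramp, stays there for a time $\tau$, and returns along a fixed ramp. The ramps are constant near their ends. The negative of a plateau is also allowed.
\end{itemize}
A \emph{word} $G$ is a finite concatenation of pieces, written from right to left, and $|G|$ is its duration. There is one constant $K$ that bounds $f$ and $U_i$ in $C^4$, \emph{for all words} and all $d$ near $1$.

We denote by $G^i(k,d)$ the propagator of \eqref{eq:OS} along $G$. For $d=1$ the index $i$ is irrelevant, and we write $G(k)$. An unadorned exponent such as $G^n$ means repetition. The propagators are compact and analytic in $(k,d)$ near real values. They are injective with dense range, by backward uniqueness for the equation and its adjoint. Changing the sign of $k$, or of $g$, conjugates them. The energy estimate gives
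\begin{equation}\label{eq:largek}
\|G(k)\|\le e^{(C|k|-k^2)|G|}.
\end{equation}
Even and odd functions of $y$ are preserved. We treat them separately and write $\kappa=(\text{parity},k)\in\cK=\{\text{even},\text{odd}\}\times[0,\infty)$. In this section a prime means $\partial_k$, and $\rho$ is the spectral radius.

\subsection{Interaction of the Stokes modes}
Let $k>0$. According to the parity, let $H=\cosh ky/\cosh k$ or $H=\sinh ky/\sinh k$. Put $h=H_y(1)$ and $\omega=h^2-h$. Then $h'>0$, and $h>1$ in the odd case. The eigenvalues of $A$ in a given parity are simple. They and their eigenfunctions are
\[
\lambda_j=k^2+m_j^2,\qquad\phi_j=H-u_j,\qquad u_j=\frac{\cos m_jy}{\cos m_j}\ \text{ or }\ \frac{\sin m_jy}{\sin m_j},\qquad j\ge1,
\]
where
\begin{equation}\label{eq:mj}
m_j+\arctan\frac h{m_j}=j\pi\ \text{ (even)},\qquad m_j+\arctan\frac h{m_j}=\big(j+\tfrac12\big)\pi\ \text{ (odd)}.
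\end{equation}
Direct computation gives
\begin{equation}\label{eq:ident}
\Delta_k\phi_j=\lambda_ju_j,\qquad\|\phi_j\|^2=\lambda_j\frac{m_j^2+\omega}{m_j^2},\qquad\frac{d(m_j^2)}{dh}=-\frac{2m_j^2}{m_j^2+\omega}.
\end{equation}
Let $P$ be the orthogonal projection on $\phi_1$.

In the normalized eigenbasis, $\partial_\alpha L_\alpha|_{\alpha=0}$ has entries $-\im ke^{-\lambda_i}M_{ij}$. By Duhamel's formula and \eqref{eq:flat},
\begin{equation}\label{eq:M}
M_{ij}=\hat g(\xi)\,\Phi(\xi)\,\frac{(B_{\cW(\xi,\cdot)}\phi_j,\phi_i)}{\|\phi_i\|\|\phi_j\|}\in\R,\qquad\xi=\lambda_j-\lambda_i,
\end{equation}
where $\hat g(\xi)=\int g_0(t)e^{-\xi t}dt>0$.

\begin{lemma}\label{lem:irr}
Let $k>0$. For fixed $i,j$ and all large $J$ we have $M_{iJ}M_{Jj}\ne0$. Consequently, given a vector $\phi\ne0$ and a continuous functional $\ell\ne0$ of the same parity, there is a word $G$ with $\ell(G\phi)\ne0$.
\end{lemma}

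\begin{proof}
Write $m=m_J$ and $\mu=|\xi|^{1/2}$. A constant profile contributes nothing to off-diagonal entries. Hence, up to nonzero factors depending only on $\mu$, the scalar products in \eqref{eq:M} are
\begin{align*}
I_{iJ}&=\int_0^1\frac{\cosh\mu y}{\cosh\mu}\,(\mu^2\phi_J-\lambda_Ju_J)\,\phi_i\,dy,&\mu^2&=m^2-m_i^2,\\
I_{Jj}&=\int_0^1\cos\mu y\,(\mu^2\phi_j+\lambda_ju_j)(u_J-H)\,dy,&\mu^2&=m^2-m_j^2.
\end{align*}
In the first integral substitute $s=m(1-y)$. Then $u_J=\cos s-\frac hm\sin s$ and $m^2\phi_i\to\lambda_is^2/2$. By dominated convergence,
\begin{equation}\label{eq:I1}
mI_{iJ}\to\frac{\lambda_i}2\int_0^\infty e^{-s}(1-2\cos s)s^2\,ds=\frac{3\lambda_i}2.
\end{equation}
In the second integral, the part containing $\lambda_ju_j$ is $O(1)$. The terms $\mu^2\phi_j$ times a factor oscillating with frequency $\mu$ or $m+\mu$ are also $O(1)$, by two integrations by parts on $(-1,1)$. The remaining frequency is $m-\mu=m_j^2/(2m)+O(m^{-3})$. We have $\int_0^1\phi_j=h\lambda_j/(k^2m_j^2)$ in the even case and $\int_0^1y\phi_j=(h-1)\lambda_j/(k^2m_j^2)$ in the odd case. Therefore
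\begin{equation}\label{eq:I2}
I_{Jj}=\frac{m^2h\lambda_j}{2k^2m_j^2\cos m}+O(1)\ \text{ (even)},\qquad I_{Jj}=\frac{m(h-1)\lambda_j}{4k^2\sin m}+O(1)\ \text{ (odd)}.
\end{equation}
It remains to check the factor $\Phi$. It is positive for $\xi>0$, and $\Phi(-\mu^2)=0$ only if $\tan\mu=\mu$. This fails for large $J$: in the even case $\tan\mu\to0$, and in the odd case $\mu\cot\mu\to h+m_j^2/2>1$.

Suppose now that $\ell(G\phi)=0$ for all words. Differentiate $\ell(R_{\tau_3}L_{\alpha_2}R_{\tau_2}L_{\alpha_1}R_{\tau_1}\phi)$ in $\alpha_1$ and $\alpha_2$ at $0$. Uniqueness of Dirichlet series in $\tau_1,\tau_2,\tau_3$ gives $\ell(\phi_i)M_{iJ}M_{Jj}(\phi,\phi_j)=0$ for all $i,J,j$. This is impossible.
\end{proof}

Put $c(\kappa)=M_{11}$. This function is bounded and analytic, and it has the sign of
\[
\int(1-y^2)\big((\partial_y\phi_1)^2+k^2\phi_1^2\big)-\phi_1^2\,dy.
\]
It is positive for large $k$. Indeed, Legendre's inequality $\int(1-y^2)\phi_y^2\ge2\int(\phi-\frac12\int\phi)^2$ implies $\int\phi^2\le\int(1-y^2)(\phi_y^2+C\phi^2)$. Thus $kc$ is not constant in either parity, and the exceptional set
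\[
\cZ=\big\{\kappa:\ k>0,\ \ c\cdot(kc)'\cdot\Phi(-\lambda_1)\sin\sqrt{\lambda_1}=0\big\}
\]
is locally finite in $\{k>0\}$.

\subsection{A critical word}
A word $G$ is \emph{simple} at $\kappa$ if $G(\kappa)$ has an algebraically simple eigenvalue $\beta_G=e^{\Gamma_G}$ of modulus strictly larger than the rest of the spectrum. It is \emph{regular} if, in addition, the spectral projection $P_G$ satisfies $\|P_G-P\|<1/4$. Rests are regular. For regular words $P_GP_{\tilde G}\ne0$, so every product of these rank-one projections has nonzero trace.

The eigenvalue of a simple word continues analytically to an eigenvalue $e^{\Gamma^i_G}$ of $G^i(k,d)$. We put
\[
Q_G=\frac{\Re\Gamma_G}{\lambda_1},\qquad\sens_G=\partial_d\Re\big(d^2\Gamma_G^1-\Gamma_G^2\big)\big|_{d=1}.
\]
The number $\sens_G$ compares the growth in the two outlets. It vanishes for rests.

\begin{lemma}\label{lem:amp}
There are a word $G_0$ and a compact set $\cK_0\subset\{k>0\}$ such that $\{\rho(G_0)\ge1\}\subset\cK_0$, the word $G_0$ is regular wherever $\rho(G_0)\ge1$, and $Q_{G_0}>3$ somewhere.
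\end{lemma}

\begin{proof}
Let $\sigma(\kappa)$ be the spectral bound of $\mathcal A=-A-\im k\mathcal RB_{U_P}$. It is continuous, and negative for small and for large $k$. By Theorem~\ref{thm:GGN}, $r=\max\sigma/\lambda_1$ is positive. Let it be attained at $\kappa_1$, and put $\cK_0=\{\sigma\ge r\lambda_1/2\}$.

At $\kappa_1$, let $P_+$ be the spectral projection of an eigenvalue with real part $\sigma$. Write $\Pi_\tau=D_-e^{\tau\mathcal A}D_+$, where the ramps $D_\pm$ are injective with dense range. By Lemma~\ref{lem:irr} there is a word $G_+$ with $P_+D_+G_+\phi_1\ne0$, and then a word $G_-$ with $(G_-D_-P_+D_+G_+\phi_1,\phi_1)\ne0$. The Laplace transform of $\tau\mapsto(G_-\Pi_\tau G_+\phi_1,\phi_1)$ therefore has a pole with real part $\sigma(\kappa_1)$. Hence
\[
\limsup_{\tau\to\infty}\tau^{-1}\log|(G_-\Pi_\tau G_+\phi_1,\phi_1)|\ge r\lambda_1(\kappa_1).
\]

Take $G_0=R_sG_-\Pi_\tau G_+R_s$, where $2s=(r-\eta)\tau$ and $\eta>0$ is small. Then $\|PG_0P\|\to\infty$ at $\kappa_1$ along a sequence $\tau\to\infty$. On compact sets, $\|e^{\tau\mathcal A}\|\le Ce^{(\sigma+\eta)\tau}$. Together with \eqref{eq:largek}, this gives $\|G_0\|\to0$ uniformly off $\cK_0$. On $\cK_0$ it gives
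\[
\|G_0-PG_0P\|\le Ce^{(\sigma+\eta)\tau-(\lambda_1+\lambda_2)s}\to0
\]
uniformly, if $\eta$ is small. A large $\tau$ in the sequence has the required properties.
\end{proof}

\begin{lemma}\label{lem:filters}
There are words $G_1,\dots,G_q$, regular on $\cK_0$, such that $Q=(Q_{G_1},\dots,Q_{G_q})$ is injective on $\cK_0$, and the vectors $Q'$ and $\sens=(\sens_{G_1},\dots,\sens_{G_q})$ are linearly independent at each point of $\cK_0$.
\end{lemma}

\begin{proof}
Let $G=L_{\alpha_2}R_{\tau-1}L_{\alpha_1}$ with small $\alpha_1,\alpha_2$, and put
\[
s^i_G=e^{\lambda_1|G|/d_i^2}\tr(PG^i(k,d)),
\]
which is close to $1$. For large $t$ the word $R_tGR_t$ is regular on $\cK_0$, and its $\Gamma^i$ equals $-\lambda_1(2t+|G|)/d_i^2+\log s^i_G+o(1)$, with all derivatives. By compactness, and because injective immersions of compact sets are stable in $C^1$, it suffices to prove two statements:
\begin{enumerate}
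\item[(a)] the functions $\lambda_1^{-1}\log|s_G|$ separate the points of $\cK_0$;
\item[(b)] at each point of $\cK_0$, no relation
\[
a_1\big(\lambda_1^{-1}\log|s_G|\big)'+a_2\lambda_1^{-1}\partial_d\big(d^2\log|s^1_G|-\log|s_G^2|\big)\big|_{d=1}=0
\]
with $(a_1,a_2)\ne0$ holds for all these $G$.
\end{enumerate}

Put $\delta_J=\lambda_J-\lambda_1=m_J^2-m_1^2$. Duhamel's formula gives
\begin{equation}\label{eq:dirichlet}
\partial_{\alpha_1}\partial_{\alpha_2}\log|s^i_G|\big|_{\alpha=0}=\sum_{J\ge2}C^i_J(\kappa,d)\,e^{-\delta_J\tau/d_i^2}.
\end{equation}
At $d=1$ the coefficients are $C_J=-k^2M_{1J}M_{J1}$, and they are nonzero for large $J$. The $C^i_J$ and their first derivatives are $O(e^{CJ^2})$, so for large $\tau$ we may differentiate term by term.

Suppose that $\kappa$ and $\tilde\kappa$ are not separated. Then their exponents in \eqref{eq:dirichlet} agree, with finitely many exceptions. Put $b=m_1^2-\tilde m_1^2$ and $\tilde m=\sqrt{m^2-b}$. For large $m=m_J$, the number $\tilde m$ solves \eqref{eq:mj} for $\tilde\kappa$, and $m-\tilde m\to0$. So the parities agree, and
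\[
m+\arctan(h/m)-\tilde m-\arctan(\tilde h/\tilde m)=0.
\]
The left side is analytic at $m=\infty$, and therefore vanishes identically. Differentiating in $m$ shows that $m/\tilde m$ is a rational function. Hence $b=0$, $h=\tilde h$ and $\kappa=\tilde\kappa$. This proves (a).

In a relation as in (b), the coefficients of $\tau e^{-\delta_J\tau}$ give $a_1\delta_J'=2a_2\delta_J$ for large $J$. By \eqref{eq:ident}, $\delta_J'\to-2h'\omega/(m_1^2+\omega)$, whereas $\delta_J\to\infty$. Thus $a_2=0$, and also $a_1=0$ unless $h=1$.

Finally let $h=1$, so that the parity is even and all $\delta'_J$ vanish. If $a_1\ne0$, then $(C_J/\lambda_1)'=0$ for all $J$. Now $C_J/\lambda_1$ is a function of $\delta_J$ alone times
\[
\Upsilon_J=\frac{k^2I_{1J}I_{J1}}{\lambda_1\|\phi_1\|^2\|\phi_J\|^2},
\]
so $\Upsilon_J'=0$ for large $J$. By \eqref{eq:ident}, \eqref{eq:I1} and \eqref{eq:I2},
\[
(-1)^JJ\pi\,\Upsilon_J\to\frac{3h}{4(m_1^2+\omega)}.
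\]
These asymptotics are uniform for complex $k$ near the given point, since $m_J-J\pi=O(1/J)$ there. They may therefore be differentiated. At $h=1$ the $h$-derivative of the limit is $3(m_1^2+1)/(4m_1^4)\ne0$, a contradiction.
\end{proof}

\begin{definition}
A formal combination $\sum a_iG_i$ of words, with $a_i>0$, is \emph{critical} at a point $\kappa_*\notin\cZ$ with $k_*>0$ if the following hold:
\begin{itemize}
\item $\sum a_i\log\rho(G_i(\kappa))<0$ for all $\kappa\ne\kappa_*$;
\item all $G_i$ are simple at $\kappa_*$;
\item at $\kappa_*$, with $\Gamma=\sum a_i\Gamma_{G_i}$,
\[
\Re\Gamma=0,\qquad\Re\Gamma''<0,\qquad\Im\Gamma'<0,\qquad\sum a_i\sens_{G_i}\ne0.
\]
\end{itemize}
\end{definition}

The inequality $\Im\Gamma'<0$ says that the neutral waves have positive group velocity. By \eqref{eq:largek} only a compact set of $\kappa$ matters. Hence a small perturbation of a critical combination is critical at a nearby point, provided the maximum of $\Re\Gamma$ is kept equal to zero.

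We turn combinations into words as follows. Suppose that the $G_i$ are regular at $\kappa_*$, and that $n_i=na_i+O(1)$ with $n\to\infty$. In a fixed complex neighbourhood of $(k_*,1)$, and for both outlets,
\begin{equation}\label{eq:product}
G_q^{n_q}\cdots G_1^{n_1}=e^{\sum n_i\Gamma_{G_i}}\big(P_{G_q}\cdots P_{G_1}+o(1)\big).
\end{equation}
The limit in brackets has rank one and nonzero trace. The product is therefore simple, and its $\Gamma$ is $\sum n_i\Gamma_{G_i}+\log\tr(P_{G_q}\cdots P_{G_1})+o(1)$. By Cauchy's estimates this expansion may be differentiated, also in any further analytic parameter. If the combination is critical, the norm of the product tends to zero uniformly outside each neighbourhood of $\kappa_*$. This follows from the spectral radius formula, compactness and \eqref{eq:largek}.

\begin{proposition}\label{prop:critical}
There is a word $S_0$, critical and regular at a point $\kappa_*$ where $G_0$ is regular and $Q_{G_0}>2$. If $S_p$ is obtained by lengthening its last rest by $p$, then $\Re\partial_p\Gamma_{S_p}<0$ at $(\kappa_*,0)$.
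\end{proposition}

\begin{proof}
For $a\in(0,a_0)^q$ let $r(a)$ be the maximum of $Q_{G_0}+a\cdot Q$ on $\{\rho(G_0)\ge1\}$. If $a_0$ is small, then $r(a)>2$ and $Q_{G_0}>2$ at all maximizers. Moreover
\[
\log\rho(G_0)+\sum a_i\log\rho(G_i)-r(a)\lambda_1
\]
vanishes at the maximizers and is negative elsewhere in $\cK$. We claim that for almost every $a$ the maximizer $\kappa_*$ is unique and nondegenerate, lies outside $\cZ$, and satisfies $\sens_{G_0}+a\cdot\sens\ne0$.

The convex function $r$ is differentiable almost everywhere. Where it is, every maximizer satisfies $Q(\kappa)=\nabla r(a)$, so the maximizer is unique. Since $Q'\neq0$, the set $\{(\kappa,a):Q_{G_0}'+a\cdot Q'=0\}$ is a manifold of dimension $q$. Sard's theorem for its projection on $a$ gives nondegeneracy. By Lemma~\ref{lem:filters}, its subsets where $\kappa\in\cZ$ or $\sens_{G_0}+a\cdot\sens=0$ are submanifolds of dimension $q-1$. Their projections are null sets, and the claim follows.

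Fix such an $a$ and consider $G_0+\sum a_iG_i+\frac r2L_\alpha+\frac r2R_1$. We have
\begin{equation}\label{eq:drift}
\Gamma_{L_\alpha}=-\lambda_1-\im\alpha kc+O(\alpha^2).
\end{equation}
A change of order $\alpha^2$ in the coefficient of $R_1$ keeps the maximum equal to zero, and the maximizer moves by $O(\alpha^2)$. The value of $\Im\Gamma'$ at the maximizer changes by $-\frac r2\alpha(kc)'+O(\alpha^2)$, so it is nonzero for small $\alpha\ne0$. If it is positive, we replace $g$ by $-g$ in all words, including $G_0$. We now have a critical combination.

Apply \eqref{eq:product} to it, with half of the rest placed at each end and the last rest lengthened by $p$. The spectral projection of the product tends to $P$. Its exponent is $n\Gamma+O(1)-p\lambda_1+o(1)$, where the $O(1)$ term is independent of $p$. For large $n$, a bounded value of $p$ makes the maximum of the real part equal to zero. The resulting word is $S_0$.
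\end{proof}

\subsection{The flux}
We need a neutral multiplier equal to $1$, and a neutral mode that can be excited from the wall. For a word $G$ and $d=1$, write $U=U_1=U_2$. Let $v_G(k)$ be the final value of the solution of the differential equation in \eqref{eq:OS} with zero initial value and
\[
\phi(t,\pm1)=0,\qquad\phi_y(t,-1)=0,\qquad\phi_y(t,1)=U_y(t,1).
\]
These data are lifted by $\zeta U$, where $\zeta(y)$ is smooth, equal to $0$ near $-1$ and to $1$ near $1$. By linearity,
\begin{equation}\label{eq:cocycle}
v_{G\tilde G}=v_G+Gv_{\tilde G},\qquad v_{R_\tau}=0.
\end{equation}
At a point $\kappa$, we understand $v_G$ as its component of the corresponding parity.

\begin{proposition}\label{prop:flux}
For every large integer $N$ there are $p=p(N)>0$ and a word $Y$ with the following properties. First, $p(N)\to0$ as $N\to\infty$, and $\max_\cK\rho(S_p)<1$. Second, for every large $n$ there are $\alpha=O(1/n)$ and $\theta=O(1)$ such that
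\begin{equation}\label{eq:F}
F=Y\,L_\alpha^n\,S_p^{Nn}\,R_{n+\theta}\,G_0^n
\end{equation}
is critical at a point $\kappa_\sharp$, where $\beta_F=1$ and $P_Fv_F\ne0$.
\end{proposition}

\begin{proof}
Since $Q_{G_0}(\kappa_*)>2$ and $\Re\partial_p\Gamma_{S_p}<0$, there is $p>0$ of order $1/N$ for which $S_p+N^{-1}(G_0+2R_1)$ is critical at a point $\kappa_N$ near $\kappa_*$. For this $p$ we have $\max\rho(S_p)<1$. Put $\Gamma=N\Gamma_{S_p}+\Gamma_{G_0}-2\lambda_1$. At $\kappa_N$, let $\ell_0$ be a left eigenvector of $G_0$ for $\beta_0=\beta_{G_0}$. Then $|\beta_0|>1$ and $\ell_0(\phi_1)\ne0$.

\emph{Choice of $Y$.} We require, at $\kappa_N$,
\begin{equation}\label{eq:Y}
\ell_0(Y\phi_1)\ne0,\qquad\ell_0(v_Y)+\frac{\ell_0(v_{G_0})}{\beta_0-1}\ne0.
\end{equation}
If $\ell_0(v_{G_0})\ne0$, take $Y=R_1$. Otherwise take $Y=R_\tau L_{\tilde\alpha}$. To first order in $\tilde\alpha$, the problem defining $v_{L_{\tilde\alpha}}$ is a Stokes problem. Testing it with $\phi_1$ gives $\frac d{dt}(\phi,\phi_1)=-\lambda_1(\phi,\phi_1)-\lambda_1U_y(t,1)$. Hence
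\[
(v_{L_{\tilde\alpha}},\phi_1)=\tfrac32\,\tilde\alpha\,e^{-\lambda_1}\hat g(-\lambda_1)\Phi(-\lambda_1)\sqrt{\lambda_1}\sin\sqrt{\lambda_1}+O(\tilde\alpha^2).
\]
The linear term is nonzero because $\kappa_N\notin\cZ$. So \eqref{eq:Y} holds if we take first $\tau$ large and then $\tilde\alpha\ne0$ small.

\emph{Choice of $\alpha$ and $\theta$.} Put $\alpha=b/n$, with $0\le b\le4\pi/|kc(\kappa_N)|$, and let $\theta$ range in a large compact interval. By the argument for \eqref{eq:product}, together with \eqref{eq:drift} and the first part of \eqref{eq:Y}, the word $F$ is simple near $\kappa_N$ and
\[
\Gamma_F=n\Gamma+\Gamma_\circ-\theta\lambda_1-\im bkc+o(1).
\]
Here $\Gamma_\circ$ is analytic in $k$ and independent of $n,\theta,b$. Away from $\kappa_N$ we have $\|F\|\to0$.

Thus $\Re\Gamma_F$ has a unique, nondegenerate maximizer $k_n$, and
\[
n(k_n-k_N)\to-\frac{\Re\Gamma_\circ'-\theta\lambda_1'}{\Re\Gamma''},\qquad\Re\Gamma_F(k_n)\to\Re\Gamma_\circ-\theta\lambda_1,
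\]
with the right sides evaluated at $\kappa_N$. The maximum is strictly decreasing in $\theta$. It vanishes for a unique $\theta_n(b)$, which is continuous in $b$ and converges uniformly to a constant. With this choice $F$ is critical, because the remaining inequalities are dominated by their terms of order $n$. Moreover
\[
\Im\Gamma_F(k_n)=n\Im\Gamma(\kappa_N)+\text{const}-b\,kc(\kappa_N)+o(1).
\]
By the intermediate value theorem this lies in $2\pi\Z$ for some $b$. Then $\beta_F=1$.

\emph{The wall term.} Write $F=F_\circ G_0^n$ and evaluate all operators, as well as $\beta_0$, at $k_n$. The operators $\beta_0^nF_\circ$ are bounded, and
\[
F=\beta_0^nF_\circ P_{G_0}+o(1),\qquad v_{G_0^n}=\sum_{j<n}G_0^jv_{G_0}=\beta_0^n\Big(\frac{P_{G_0}v_{G_0}}{\beta_0-1}+o(1)\Big).
\]
The first formula shows that suitably normalized left eigenvectors $\ell_n=\ell_nF$ converge to $\ell_0$. Also $v_{L_\alpha^n}=O(1/n)$, $L_\alpha^n\to0$, and $v_{S_p^{Nn}}$ is bounded. By \eqref{eq:cocycle},
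\[
v_F=v_Y+\frac{Fv_{G_0}}{\beta_0-1}+o(1).
\]
So $\ell_n(v_F)$ converges to the nonzero number in \eqref{eq:Y}.
\end{proof}

We finally pass from wavenumbers to the strip. A word acts on $X$ as the Fourier multiplier $G(k)$. On $X_\gamma$ it is conjugate to the multiplier $G(k-\im\gamma)$. Let $X^k$ be $H^2_0(-1,1)$ with the norm induced by $X$ at wavenumber $k$.

\begin{lemma}\label{lem:strip}
\begin{enumerate}
\item[(a)] For each word $G$, the norm of $G(k-\im\gamma)$ on $X^k$ is at most $1/2$ for all large $|k|$ and small $|\gamma|$.
\item[(b)] If $\max_\cK\rho(G)<1$, then a power of $G$ has norm at most $1/4$ on $X_\ul$, for a suitable $\gamma'$. The same holds for $G^1(\cdot,d)$.
\item[(c)] There are $\gamma\in(0,\gamma_0)$ and $n_0$ such that $S_p^{n_0}$ has norm at most $1/4$ on $X_\gamma$ for all small $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every word ends with an interval on which $g=0$. By \eqref{eq:largek} and Stokes smoothing, $\|G(k)\phi\|_{X^k}\le C\|\phi\|\le C|k|^{-1}\|\phi\|_{X^k}$. Continuity with respect to the weight (Lemma~\ref{lem:linear}) gives (a).

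If $\rho(G(k-\im\gamma))<1$ for all real $k$, then (a) and compactness show that $G^n\to0$ in operator norm on $X_\gamma$. Taking $\gamma=0$ and using continuity in the weight again gives (b).

Near $k_*$ we have $\Re\Gamma_{S_0}(k-\im\gamma)=\Re\Gamma_{S_0}(k)+\gamma\Im\Gamma_{S_0}'(k)+O(\gamma^2)<0$ for small $\gamma>0$. The same holds near $-k_*$ by conjugation. Elsewhere the spectral radius stays below $1$ by continuity. This proves (c) for $p=0$, and hence for small $p$.
\end{proof}

\section{The full nonlinear problem}\label{sec:nonlinear}

Let $\chi(x)$ be smooth, with $\chi=0$ for $x\le-1$ and $\chi=1$ for $x\ge1$. The channel will be the image of $\Sigma$ under
\begin{equation}\label{eq:map}
(x,y)\mapsto\big(D(x)x,\ D(x)y+a(x)\zeta(y)\big),\qquad D=d+(1-d)\chi,
\end{equation}
where $d$ is close to $1$ and $a\in C_c^\infty(-1,1)$ is small. The metric $\met$ equals $d^2I$ for $x\le-1$ and $I$ for $x\ge1$.

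The function $g$ in \eqref{eq:flat} is the periodic repetition of $F_s$, which is the word \eqref{eq:F} with the rest $R_{n+\theta}$ lengthened by a small amount $s$. Thus $T=|F|+s$. Put
\[
\Theta_i=\int_0^yU_i\,dy,\qquad\Theta=(1-\chi)\Theta_1+\chi\Theta_2,
\]
and let $\Theta^0$ be the common value of these functions for $d=1$.

\subsection{First step: a contraction valid for all solutions}
By Proposition~\ref{prop:bound} there is $M$, \emph{independent of the word}, that bounds all solutions in $L^\infty(H^2_\ul)$. We enlarge it so that $\|\Theta_i\|_{H^2_\ul}+1\le M$. Call \emph{transport phase} the part of each period occupied by $S_p^{Nn}$.

\begin{proposition}\label{prop:contraction}
We can fix $N$, $n$ and $\eta_1>0$ so that the following holds whenever $d-1$, $s$ and $a$ are small enough.
\begin{enumerate}
\item[(a)] Let $\Psi_1,\Psi_2$ be bounded by $M$ in $H^2_\ul$, and within $\eta_1$ of $\Theta^0$ in that norm during the transport phase. Then the propagator of $\cL[\Psi_1,\Psi_2]$ from the beginning of one transport phase to the beginning of the next has norm at most $1/2$ on $X_\gamma$.
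\item[(b)] Every solution is within $\eta_1$ of $\Theta^0$ during every transport phase.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $\gamma$ and $n_0$ from Lemma~\ref{lem:strip}(c). Fix $N$ so large that this lemma applies to $p(N)$ and
\[
\frac{N\log2}{n_0}>C_M(|G_0|+2)+1.
\]
By Lemma~\ref{lem:linear}, if $\eta_1$ and $\met-I$ are small, each group of $n_0$ copies of $S_p$ contributes a factor at most $1/2$ to the propagator in (a). The remainder of the period has length at most $n(|G_0|+2)+C$, with $C$ independent of $n$. The norm in (a) is therefore at most
\[
C_M\,e^{C_M(n(|G_0|+2)+C)}\,2^{-\lfloor Nn/n_0\rfloor},
\]
which is below $1/2$ for large $n$.

For (b), choose $n_1$ such that $S_p^{n_1}$ has norm at most $1/4$ on $X_\ul$. Divide the transport phase into windows of $n_1$ copies, the last possibly shorter. The function $\psi=\Psi-\Theta$ solves $\cL[\Psi,\Theta]\psi=-\cP(\Theta)$. The $\FF_\ul$ norm $\eta$ of the right side on a window tends to zero with $d-1$ and $a$.

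If $\|\psi\|_{X_\ul}\le\eta_2$ at the beginning of a window, Lemma~\ref{lem:linear} gives $\|\psi\|_{X_\ul}\le C(\eta_2+\eta)$ throughout it. Fix $\eta_2$ small, independently of $n$. Then $\Psi$ is within $\eta_1$ of $\Theta^0$ on the window, and the propagator of $\cL[\Psi,\Theta]$ across a full window has norm at most $1/2$ on $X_\ul$. At its end, $\|\psi\|_{X_\ul}\le\eta_2/2+C\eta\le\eta_2$, so the bound propagates. It holds at the beginning of the transport phase if $n$ is large, by Corollary~\ref{cor:rest} applied to the preceding rest.
\end{proof}

From now on $F$ is fixed.

\subsection{Second step: the wave train and the channel}
To keep the time period fixed while $s$ varies, we reparametrize time inside the long rest. This multiplies the terms without time derivative by a smooth factor $1+O(s)$, and we leave it implicit. In this subsection the spaces $\EE$ and $\FF$ consist of time-periodic functions. Let $\cL_0=\cL[\Theta^0,\Theta^0]$ for $\met=I$ and $s=0$.

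\begin{lemma}\label{lem:wave}
For small $\varepsilon$ and $d-1$ there are smooth functions $k(\varepsilon,d)$ and $s(\varepsilon,d)$, equal to $k_\sharp$ and $0$ at $(0,1)$, and a solution $\Theta_2+V$ in the Euclidean strip for the word $F_s$. The function $V$ is periodic in $t$, has period $2\pi/k$ in $x$, and is $O(\varepsilon)$ in $\EE_\ul$. If $\varepsilon\ne0$, then $V(t)\ne0$ for all $t$. There are pairs $(\varepsilon,d)$ arbitrarily close to $(0,1)$, with $\varepsilon\ne0$, such that
\begin{equation}\label{eq:leftstable}
\max_{\kappa\in\cK}\rho\big(F^1_s(\kappa,d)\big)<1.
\end{equation}
\end{lemma}

\begin{proof}
This is the usual Hopf argument. Use $kx\in\R/2\pi\Z$ as the space variable. On this bounded domain the period map is compact, so $\cL_0:\EE\to\FF$ is Fredholm of index zero. At $k=k_\sharp$ its kernel is spanned by the real and imaginary parts of the neutral mode, because $F$ is critical and $\beta_F=1$. Let $V_\sharp$ be the real part, and seek $V=\varepsilon(V_\sharp+\tilde V)$ with $\tilde V$ in a complement of the kernel.

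The expression $\varepsilon^{-1}\cP(\Theta_2+V)$ is smooth in all variables, including at $\varepsilon=0$. By first-order perturbation of a simple eigenvalue, its derivative in $(\tilde V,k,s)$ is invertible if $\partial_k\beta_F$ and $\partial_s\beta_F$ are linearly independent over $\R$. They are: the first is nonzero and purely imaginary, and the second has negative real part. The implicit function theorem gives $V$, $k$ and $s$. If $V$ vanished at one time, it would vanish identically, by forward uniqueness and periodicity.

At $\varepsilon=0$ we have $\Re\Gamma^2_{F_s}(k,d)=0$ along the curve $k(0,d),s(0,d)$. Differentiate this at $d=1$, using $\Re\Gamma_F'(\kappa_\sharp)=0$. Since the maximum at $\kappa_\sharp$ is unique and nondegenerate, we find
\[
\frac{\partial}{\partial d}\max_\kappa\log\rho\big(F^1_{s(0,d)}(\kappa,d)\big)\Big|_{d=1}=\Re\partial_d\big(\Gamma^1_F-\Gamma_F^2\big)=\sens_F\ne0.
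\]
So \eqref{eq:leftstable} holds for $\varepsilon=0$ and $d$ on one side of $1$. For each such $d$ it persists for small $\varepsilon\ne0$.
\end{proof}

Fix a real two-dimensional space $\mathcal B\subset C_c^\infty(-1,1)$ on which $a\mapsto\hat a(k_\sharp)\in\mathbf C$ is bijective. From here on a hat denotes the Fourier transform in $x$.

\begin{lemma}\label{lem:glue}
There is $\gamma_1>0$ such that, for small $\varepsilon$ and $d-1$, equation \eqref{eq:psi} has a time-periodic solution
\[
\Psi_*=\Theta+\chi V+z,\qquad\cosh(\gamma_1x)\,z\in\EE,
\]
in the channel \eqref{eq:map}, for some $a\in\mathcal B$ of size $O(|\varepsilon|+|d-1|)$.
\end{lemma}

\begin{proof}
All spaces in this proof carry the weight $\cosh\gamma_1x$. The function $\Theta^0$ is entire in $y$ and solves the Euclidean equation in the whole plane. For $d=1$, its composition with \eqref{eq:map} therefore solves the equation with metric $\met$, and it equals $\Theta^0+a\zeta U+O(a^2)$. It follows that, at $\varepsilon=0$ and $d=1$, the linearization of $\cP(\Theta+z)$ in $(z,a)$ is
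\[
\mathcal T(z,a)=\cL_0(z-a\zeta U).
\]

We show that $\mathcal T:\EE\times\mathcal B\to\FF$ has a bounded right inverse. Given $G\in\FF$, let $b\in X$ be the value after one period of the solution of $\cL_0z=G$ with zero initial value. Solving $\mathcal T(z,a)=G$ with periodic $z$ amounts to
\begin{equation}\label{eq:periodic}
(I-F(k))\,\widehat{z(0)}(k)=\hat b(k)-\hat a(k)v_F(k).
\end{equation}
The right side is holomorphic for $|\Im k|<\gamma_1$, with uniform $L^2$ bounds on horizontal lines. If $\gamma_1$ is small, $(I-F(k))^{-1}$ is meromorphic near the closed strip, and its only poles are simple ones at $\pm k_\sharp$. It is bounded away from these poles, by Lemma~\ref{lem:strip}(a). The residue at $k_\sharp$ is a multiple of $P_F$.

Since $P_Fv_F\ne0$, there is exactly one $a\in\mathcal B$ with $P_F(\hat b-\hat av_F)=0$ at $k_\sharp$. The corresponding condition at $-k_\sharp$ follows by conjugation. With this $a$ both poles are removed, and by the Paley--Wiener theorem \eqref{eq:periodic} defines $z(0)$ in the weighted space $X$. This gives the right inverse.

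Now write $\cP(\Theta+\chi V+z)=\mathcal T(z,a)+\mathcal E(z,a)$. The function $\Theta+\chi V$ is an exact solution for $|x|\ge1$. Hence $\mathcal E(0,0)$ is supported in $|x|\le1$ and has norm $O(|\varepsilon|+|d-1|)$. On a ball of radius $r$, the map $\mathcal E$ has Lipschitz constant $O(|\varepsilon|+|d-1|+r)$. The contraction principle concludes the proof.
\end{proof}

\subsection{Third step: uniqueness}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $(\varepsilon,d)$ satisfying \eqref{eq:leftstable}, with $\varepsilon\ne0$. Take it so close to $(0,1)$ that Lemma~\ref{lem:glue} and Proposition~\ref{prop:contraction} apply, that $\Theta_1$ is within $\eta_1/2$ of $\Theta^0$, and that the walls are $\delta$-close to $y=\pm1$ in $C^l$. The velocity $u_*$ of $\Psi_*$ satisfies (i), with $v=\nabla^\perp V$.

Let $\mathcal C$ be the class of solutions with $\sup_{t\in\R}\|\Psi-\Theta\|_{X_\gamma}<\infty$. By Proposition~\ref{prop:contraction}, the $X_\gamma$ norm of the difference of two elements of $\mathcal C$ is at least halved in each period. This norm is bounded on $\R$, so it vanishes. Thus $\mathcal C$ has at most one element.

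Let $\Psi$ be a solution satisfying \eqref{eq:left}. For large $R$, the function
\[
\tilde\psi_0=(1-\chi(x+R))\,(\Psi-\Theta_1)(t_0)
\]
is as small as we wish in $X_\ul$. Consider the strip with the constant metric $d^2I$. By \eqref{eq:leftstable} and Lemma~\ref{lem:strip}(b), the linearization at $\Theta_1$ is exponentially stable in $X_\ul$. Since $\cN$ is bounded and quadratic, the contraction principle gives a solution $\Theta_1+\tilde\psi$ for $t\ge t_0$, with $\tilde\psi(t_0)=\tilde\psi_0$ and
\[
\|\tilde\psi\|_{\EE_\ul(t,t+1)}\le Ce^{-c(t-t_0)}\|\tilde\psi_0\|_{X_\ul}.
\]
For large $R$, the pair $\Psi$, $\Theta_1+\tilde\psi$ satisfies the assumptions of Proposition~\ref{prop:contraction}(a). Put
\[
z=(1-\chi(x+2))\,(\Psi-\Theta_1-\tilde\psi).
\]
It is supported in $x\le-1$, where $\met=d^2I$, and $z(t_0)$ has compact support. The function $\cL[\Psi,\Theta_1+\tilde\psi]z$ is a commutator supported in $-3\le x\le-1$. By Proposition~\ref{prop:bound} it is bounded in $\FF_\gamma(t,t+1)$, uniformly in $t$. Proposition~\ref{prop:contraction}(a) now gives
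\begin{equation}\label{eq:final}
\|z(t)\|_{X_\gamma}\le C+C\,2^{-(t-t_0)/T}\|z(t_0)\|_{X_\gamma},\qquad t\ge t_0.
\end{equation}

Since $\tilde\psi\to0$, every local limit of the translates $\Psi(\cdot+jT)$, as $j\to+\infty$, belongs to $\mathcal C$. Applied to the periodic solution $\Psi_*$, this shows that $\mathcal C=\{\Psi_*\}$. By compactness, $\Psi(\cdot+jT)\to\Psi_*$ locally in $C_tH^1$, which is (ii).

If \eqref{eq:left} is uniform in $t_0$, then $R$ and the bound on $\|z(t_0)\|_{X_\gamma}$ can be chosen independently of $t_0$. Letting $t_0\to-\infty$ in \eqref{eq:final} gives $\Psi\in\mathcal C$, which is (iii).
\end{proof}

\subsection{Final considerations}
The Reynolds number $\sup|f|/\nu$ of the example is at most $K$, however small the deformation of the strip. So the restriction on the flux cannot be replaced by a restriction on the deformation. The flux itself is not explicit.

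The proof is planar, and it uses the time dependence of the flux in an essential way. It does not decide Leray's problem for a constant flux in a plane channel. Nor does it cover round pipes in three dimensions, where no analogue of Theorem~\ref{thm:GGN} is expected.

\end{document}
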